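\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\dist}{\operatorname{dist}}

\title{A note on finitely dependent tilings and spin fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\T$ be a finite set of boxes in $\Z^d$, where $d\ge2$. We show that there is a stationary finitely dependent random tiling of $\Z^d$ by translates of these boxes if and only if, in every coordinate plane, their projections tile all large rectangles. In particular, $\Z^d$ has a stationary finitely dependent perfect matching exactly when $d\ge3$. The tilings come from a general theorem. If a compact group acts on a compact connected manifold or polyhedron with finite fundamental group, then that space carries finitely dependent spin fields on $\Z^d$ which are invariant under the group and vary arbitrarily slowly. For homogeneous spaces the condition on the fundamental group is also necessary.

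The proof combines obstruction theory with Haar measure on groups of cochains.
\end{abstract}

\section{Introduction}\label{sec:intro}

This note gives a topological method for constructing finitely dependent processes, and uses it to decide, in every dimension, which sets of boxes admit a finitely dependent tiling. Write $|x|$ for the $\ell^\infty$ norm on $\Z^d$. A process $(X_x)_{x\in\Z^d}$ is \emph{$k$-dependent} if its restrictions to any two sets at distance greater than $k$ are independent. It is \emph{finitely dependent} if this holds for some $k$. A \emph{box} of shape $t=(t_1,\dots,t_d)$ is a product of integer intervals of lengths $t_1,\dots,t_d$. We view a random tiling by boxes as the process in which each site records the shape of its tile and its own position in that tile.

Our first result says that all obstructions to finitely dependent box tilings are two-dimensional.

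\begin{theorem}\label{thm:boxes}
Let $d\ge2$ and let $\T$ be a finite set of shapes. The following are equivalent.
\begin{enumerate}
\item[(i)] There is a stationary finitely dependent tiling of $\Z^d$ by boxes with shapes in $\T$.
\item[(ii)] For all $i\ne j$ and all primes $p,q$, possibly equal, some $t\in\T$ satisfies $p\nmid t_i$ and $q\nmid t_j$.
\item[(iii)] For all $i\ne j$, translates of the rectangles $t_i\times t_j$, $t\in\T$, tile every rectangle whose two sides are large enough.
\end{enumerate}
\end{theorem}

The main implication is (iii)$\Rightarrow$(i). We derive it from a statement about continuous spins. Call a field $F$ on $\Z^d$ with values in a metric space \emph{$\varepsilon$-slow} if almost surely $\dist(F_x,F_y)\le\varepsilon|x-y|$ for all $x,y$. If a group $K$ acts on that space, call $F$ \emph{$K$-invariant} if $(gF_x)_{x\in\Z^d}$ has the law of $F$ for every $g\in K$.

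\begin{theorem}\label{thm:slow}
Let $Y$ be a compact connected smooth manifold or polyhedron with finite fundamental group, equipped with a metric. Let $K$ be a compact metrizable group acting continuously on $Y$. For every $d\ge1$ and $\varepsilon>0$ there is a stationary, finitely dependent, $K$-invariant, $\varepsilon$-slow field $F:\Z^d\to Y$.
\end{theorem}

A deterministic constant field has all of these properties except $K$-invariance, and a random constant field has all except finite dependence. The theorem says that they can hold together, whatever the higher homotopy groups of $Y$ may be.

The most familiar cases of Theorem~\ref{thm:boxes} concern the nearest-neighbor graph of $\Z^d$.

\begin{cor}\label{cor:dimers}
The graph $\Z^d$ has a stationary finitely dependent perfect matching if and only if $d\ge3$. The same is true for proper edge colorings with $2d$ colors.
\end{cor}

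\begin{proof}[Proof of Corollary~\ref{cor:dimers} using Theorem~\ref{thm:boxes}]
Each color class of a proper edge coloring with $2d$ colors is a perfect matching. So it suffices to exclude matchings for $d\le2$ and to construct colorings for $d\ge3$. A perfect matching of $\Z$ is periodic. A perfect matching of $\Z^2$ is a tiling with shapes $(2,1)$ and $(1,2)$, and these violate (ii) with $p=q=2$.

For $d\ge3$, the set $\T=\{2,3\}^d\setminus\{(3,\dots,3)\}$ satisfies (ii). Take a tiling as in (i), and use the colors $1,\dots,d,1',\dots,d'$. An edge in direction $i$ between different tiles gets color $i$. To color the inside of a tile, suppose for notation that $t_1=2$, and start with one edge of color $1'$ in direction $1$. Add the other directions one at a time.
\begin{itemize}
\item If $t_i=2$, take two copies of the part built so far and join them by edges of color $i'$.
\item If $t_i=3$, take three copies. Join the first to the second by color $i'$, and the second to the third by color $1'$. Recolor the old edges of color $1'$ with $i$ in the second copy and with $i'$ in the third.
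\end{itemize}
After each step the color $1'$ forms a perfect matching of the part built, and the coloring is proper, counting also the edges that leave the tile.
\end{proof}

The hypothesis on the fundamental group in Theorem~\ref{thm:slow} cannot be dropped. For homogeneous spaces it is the exact criterion.

\begin{theorem}\label{thm:homog}
Let a compact connected Lie group $K$ act transitively on a manifold $Y$, and let $d\ge2$. Stationary, finitely dependent, $K$-invariant, $\varepsilon$-slow fields $\Z^d\to Y$ exist for all $\varepsilon>0$ if and only if $\pi_1(Y)$ is finite. In particular, for rotation-invariant unit vectors in $\R^n$, $n\ge2$, they exist if and only if $n\ge3$.
\end{theorem}

\section{Background and motivation}

The simplest finitely dependent processes are the \emph{block factors} of i.i.d.\ variables, obtained by applying one function of bounded range at every site. Burton, Goulet and Meester \cite{BGM} showed that there are others. Block factors are poor at satisfying local constraints: Alon and Feldheim \cite{AF} proved by Ramsey theory that a finite-valued block factor on $\Z$ has constant runs of every length. Holroyd and Liggett \cite{HL} then found that finite dependence is much more flexible. They constructed finitely dependent proper colorings, and deduced that every non-lattice shift of finite type on $\Z$ supports a stationary finitely dependent process. This leaves the question of which local constraints on $\Z^d$ can be satisfied by such a process.

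The standard positive method is to apply a rule of bounded range to a finitely dependent coloring. It reaches the constraints that have fast distributed algorithms; see Greb\'ik and Rozho\v{n} \cite{GR}. The standard negative method uses height functions. With it Holroyd, Schramm and Wilson \cite{HSW} excluded finitely dependent $3$-colorings of $\Z^2$. Chandgotia and Thorat \cite{CT} developed both methods for general subshifts. In particular they determined which sets of boxes admit finitely dependent tilings of $\Z^2$, in connection with a tiling problem of Gao, Jackson, Krohne and Seward \cite{GJKS}. The planar case of Theorem~\ref{thm:boxes} is therefore theirs, and so in essence is the implication (i)$\Rightarrow$(ii). We include a proof of it.

To our knowledge the case $d\ge3$ was open, even for dominoes, where neither method applies. There is no scalar height function. There is also no rule of bounded range that turns every coloring into a perfect matching, since a coloring with odd periods would yield a perfect matching of a torus with an odd number of vertices.

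Our construction starts with independent random spins on a sparse net. We join them by paths, fill in triangles, and continue with simplices of higher dimension. From dimension three on, the boundary of a simplex may fail to be null-homotopic. We remove this obstruction by adjoining a uniformly random solution of a linear equation on cochains. The solution is not a local function of the earlier data, but its \emph{law} in a region depends only on the data in that region. This is enough to preserve finite dependence.

Several ingredients are classical. Adjoining a primitive of a cocycle is the simplicial form of a step in a Postnikov tower \cite{May}, and is akin to the symmetry extensions of Wang, Wen and Witten \cite{WWW}. The random objects it produces are dissociated arrays, as in \cite{Al}. Cubes with well-separated faces come from Gao and Jackson \cite{GJ}, and edge colorings of boxes like the one above appear in \cite{BHT,GR}. The implication (ii)$\Rightarrow$(iii) belongs to the theory of brick packing \cite{KS}. Our height function is the one of Conway and Lagarias \cite{CL} and Thurston \cite{Th}, in the form used for bars by Kenyon and Kenyon \cite{KK}.

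\section{Proof of the results}

We first prove Theorem~\ref{thm:slow}, then construct the tilings, and finally prove the two negative statements. The following result supplies the sparse nets.

\begin{theorema}[Holroyd--Liggett \cite{HL}]
There is a stationary $1$-dependent proper coloring of $\Z$ with four colors.
\end{theorema}

Fix $R$. For each $v\in\Z^d$ with $0<|v|\le R$, put independent copies of this coloring on the cosets of $\Z v$, and give each site the list of its colors. The result is a stationary finitely dependent process with finitely many values, in which distinct sites at distance at most $R$ get distinct values. We call it an \emph{$R$-coloring}.

Given $N\le R$, go through the colors in a fixed order, and select every site of the current color that has no selected site within distance $N$. The selected set $S$ is a block factor of the coloring. It is an \emph{$N$-net}: its points are more than $N$ apart, and every site is within distance $N$ of it. For an integer $a\ge1$, a ball of radius $aN$ contains at most $(2a+1)^d$ points of $S$.

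\subsection{Turning cocycles into coboundaries}

Fix a compact metrizable group $K$. Below, $I$ and $J$ are nonempty finite totally ordered sets. We write $\Delta^I$ for the simplex with vertex set $I$, and $I^*$ for $I$ with a new least element $*$ added. Let $[m]=\{0,\dots,m\}$.

A \emph{system} $Z$ assigns to each $I$ a standard Borel space $Z_I$ with a Borel action of $K$. It assigns to each $J\subset I$ an equivariant Borel restriction map $z\mapsto z|_J$, and these maps are compatible under composition. It also comes with the following data. Everything depends only on the order types of the sets involved.
\begin{enumerate}
\item[(S1)] A $K$-invariant probability measure $\mu_I$ on each $Z_I$. If $z$ has law $\mu_I$, then $z|_J$ has law $\mu_J$, and the restrictions of $z$ to any two disjoint subsets of $I$ are independent.
\item[(S2)] For every $z\in Z_I$, a probability measure $\nu_z$ on $\{z'\in Z_{I^*}:z'|_I=z\}$, which is Borel and equivariant in $z$. If $z'$ has law $\nu_z$ and $J\subset I$, then $z'|_{J^*}$ has law $\nu_{z|_J}$.
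\item[(S3)] An equivariant Borel map $Z_I\to K$, called the \emph{frame}, where $K$ acts on itself by left multiplication.
\end{enumerate}

The basic example is $Z_I=K^I$ with Haar measure. Here $\nu_z$ adds a Haar distributed coordinate, and the frame is the first coordinate.

By (S3), an equivariant function on $Z_I$ can be prescribed freely on the elements whose frame is the identity, and is determined by those values. We use this whenever a choice has to be made equivariantly.

An \emph{extension} of $Z$ is a system $Z'$ with equivariant Borel maps $Z'_I\to Z_I$ that commute with restrictions. We regard functions on $Z$ as functions on any extension.

Let $K$ act by automorphisms on an abelian group $A$. An \emph{$m$-cochain} on $Z$ is an equivariant Borel map $c:Z_{[m]}\to A$. Its coboundary is
\[
\delta c(z)=\sum_{i=0}^{m+1}(-1)^i\,c\big(z|_{[m+1]\setminus\{i\}}\big),\qquad z\in Z_{[m+1]},
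\]
and $c$ is a \emph{cocycle} if $\delta c=0$. Each $z\in Z_I$ determines an ordinary simplicial cochain $c_z$ on $\Delta^I$, given by $c_z(J)=c(z|_J)$ for $|J|=m+1$.

\begin{lemma}\label{lem:compact}
Let $A$ be a compact metrizable abelian group on which $K$ acts continuously, and let $m\ge2$. Every $A$-valued $m$-cocycle $c$ on $Z$ is a coboundary on some extension of $Z$.
\end{lemma}

\begin{proof}
Define
\[
Z'_I=\{(z,\theta):\ z\in Z_I,\ \theta\in C^{m-1}(\Delta^I;A),\ \delta\theta=c_z\},
\]
with the obvious restrictions, the diagonal action of $K$, and the frame of $z$. For $|I|=m$, the map $(z,\theta)\mapsto\theta(I)$ is an $(m-1)$-cochain on $Z'$ whose coboundary is $c$. It remains to supply (S1) and (S2).

Let $G(I)$ be the compact group of $(m-1)$-cocycles on $\Delta^I$. A simplex is acyclic, so for each $z$ the solutions of $\delta\theta=c_z$ form a coset of $G(I)$. We use the following fact.
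\begin{equation}\label{eq:extend}
\begin{gathered}
\text{If $I_1,I_2\subset I$, then every $(m-1)$-cocycle on $\Delta^{I_1}\cup\Delta^{I_2}$}\\
\text{extends to an element of $G(I)$.}
\end{gathered}
\end{equation}
Indeed, each component of this subcomplex is contractible and $m-1\ge1$. So the cocycle equals $\delta\alpha$ for some $\alpha$, and we may extend $\alpha$ by zero.

To define $\mu'_I$, sample $z$ from $\mu_I$ and then sample $\theta$ from Haar measure on its coset. If $I_1,I_2$ are disjoint, then the restriction $G(I)\to G(I_1)\times G(I_2)$ is onto by \eqref{eq:extend}, so it maps Haar measure to Haar measure. Thus, given $z$, the cochains $\theta|_{I_1}$ and $\theta|_{I_2}$ are independent and Haar distributed on their cosets. These cosets depend only on $z|_{I_1}$ and $z|_{I_2}$, respectively. Hence (S1) for $Z'$ follows from (S1) for $Z$.

To define $\nu'_{(z,\theta)}$, sample $z'$ from $\nu_z$. The solutions $\theta'$ of $\delta\theta'=c_{z'}$ that agree with $\theta$ on $\Delta^I$ form a nonempty set, by \eqref{eq:extend}. This set is a coset of the group of elements of $G(I^*)$ that vanish on $\Delta^I$. Sample $\theta'$ from Haar measure on it. Applying \eqref{eq:extend} to the subsets $I$ and $J^*$ of $I^*$ shows that this group restricts onto the group of elements of $G(J^*)$ that vanish on $\Delta^J$. So, given $z'$, the cochain $\theta'|_{J^*}$ is Haar distributed among the solutions on $\Delta^{J^*}$ that agree with $\theta|_J$. This gives (S2).

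Both constructions are Borel. They are equivariant because automorphisms preserve Haar measure.
\end{proof}

Homotopy groups are usually not compact. The next lemma deals with them, at the cost of one more degree.

\begin{lemma}\label{lem:discrete}
Let $A$ be a discrete abelian group on which $K$ acts continuously through a finite quotient, and let $m\ge3$. Let $c$ be an $A$-valued $m$-cocycle on $Z$ that takes finitely many values. On some extension of $Z$ we have $c=\delta e$, where $e$ takes finitely many values.
\end{lemma}

\begin{proof}
The values of $c$ generate a $K$-invariant subgroup, so we may assume that $A$ is finitely generated. Let $V=A\otimes\R$, let $\Lambda$ be the image of $A$ in $V$, and let $\bar c$ be the image of $c$. Define a bounded $V$-valued $(m-1)$-cochain by
\[
b(z)=\int\bar c(z')\,d\nu_z(z'),\qquad z\in Z_{[m-1]}.
\]
For $z\in Z_{[m]}$ and $z'\in Z_{[m]^*}$ with $z'|_{[m]}=z$, the identity $\delta\bar c(z')=0$ reads
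\[
\bar c(z)=\sum_{i=0}^m(-1)^i\,\bar c\big(z'|_{([m]\setminus\{i\})^*}\big).
\]
Integrating against $\nu_z$ and using (S2) gives $\bar c=\delta b$.

It follows that $b$ modulo $\Lambda$ is a cocycle with values in the torus $V/\Lambda$. Its degree is $m-1\ge2$. By Lemma~\ref{lem:compact} it equals $\delta\theta$ on an extension. Using frames, lift $\theta$ to a bounded $V$-valued cochain $\tilde\theta$. Then $b-\delta\tilde\theta$ is bounded and $\Lambda$-valued, so it takes finitely many values. Lift it in turn to an $A$-valued cochain $e_1$ with finitely many values.

The cocycle $c-\delta e_1$ has image $\bar c-\delta b=0$ in $V$. So it takes values in the torsion subgroup of $A$, which is finite. By Lemma~\ref{lem:compact} it equals $\delta e_2$ on a further extension, with $e_2$ taking values in that subgroup. Put $e=e_1+e_2$.
\end{proof}

\subsection{Slowly varying fields}

Let $Y$ and $K$ be as in Theorem~\ref{thm:slow}, and suppose for now that $Y$ is simply connected. Then $\pi_n(Y)$ may be identified with the set of free homotopy classes of maps $S^n\to Y$. We recall the basic facts of obstruction theory; see \cite[Chapter~7]{DK}.

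\begin{theorema}\label{thm:obstruction}
Let $Y$ be simply connected, let $n\ge2$, and let $f$ map the $n$-skeleton of a simplex into $Y$. The classes of $f$ on the boundaries of the $(n+1)$-faces form a $\pi_n(Y)$-valued cocycle. Two maps of an $n$-face that agree on its boundary have a difference class in $\pi_n(Y)$, and when one map is given, every class occurs. If $f$ is changed on each $n$-face $J$ by the difference class $e(J)$, then the cocycle changes by $\delta e$.
\end{theorema}

Embed $Y$ in a Euclidean space as a neighborhood retract. There is $\eta>0$ such that any two maps into $Y$ at uniform distance less than $\eta$ are joined by a canonical homotopy, namely the retraction of the straight-line homotopy. This has two consequences. First, elements of $K$ near the identity act trivially on $\pi_n(Y)$, so $K$ acts on it through a finite quotient. Second, by the Arzel\`a--Ascoli theorem, an equicontinuous family of maps from a compact polyhedron into $Y$ meets only finitely many homotopy classes.

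Call a family $(f_z)_{z\in Z_I}$ of maps into $Y$ \emph{tame} if it is equicontinuous, is Borel in $z$, and satisfies $f_{gz}=gf_z$ for all $g\in K$.

\begin{lemma}\label{lem:select}
The following hold for families indexed by $Z_{[n]}$.
\begin{enumerate}
\item[(a)] If every member of a tame family of maps $\partial\Delta^{[n]}\to Y$ extends to $\Delta^{[n]}$, then the extensions can be chosen to form a tame family.
\item[(b)] Let $n\ge2$, let $(f_z)$ be a tame family of maps $\Delta^{[n]}\to Y$, and let $e$ be a $\pi_n(Y)$-valued $n$-cochain with finitely many values. There is a tame family $(f'_z)$ with the same boundary values such that $f'_z$ differs from $f_z$ by the class $e(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $K$ acts equicontinuously on $Y$, so it suffices to treat those $z$ whose frame is the identity. Split them into finitely many Borel classes, such that within a class the given maps are at distance less than $\eta$ from each other. In (b), require also that $e$ be constant on each class.

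Solve the problem for one member $z_0$ of each class. For any other member $z$, place a shrunken copy of the solution for $z_0$ inside the simplex. Fill the remaining collar with the canonical homotopy between the boundary values for $z_0$ and for $z$. The resulting family is Borel and equicontinuous. In (b), the canonical homotopy from $f_z$ to $f_{z_0}$ shows that the difference class is $e(z_0)=e(z)$.
\end{proof}

\begin{propos}\label{prop:maps}
For every $n$ there are a system $Z$ and tame families of maps $f_z:\Delta^I\to Y$, for $z\in Z_I$ and $|I|\le n+1$, such that $f_z$ restricted to $\Delta^J$ equals $f_{z|_J}$ for all $J\subset I$.
\end{propos}

\begin{proof}
Start with $Z_I=K^I$. Fix $y_0\in Y$ and send a vertex labeled $g$ to $gy_0$. Since $Y$ is connected and simply connected, Lemma~\ref{lem:select}(a) extends these maps to edges and then to triangles. This proves the claim for $n\le2$.

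Suppose that it holds for some $n\ge2$. For $z\in Z_{[n+1]}$, the maps on the faces fit together into a map $\partial\Delta^{[n+1]}\to Y$, and these maps form a tame family. Let $c(z)\in\pi_n(Y)$ be the class of this map. Then $c$ is an $(n+1)$-cochain with finitely many values, and it is a cocycle by Theorem~\ref{thm:obstruction}. As $n+1\ge3$, Lemma~\ref{lem:discrete} gives an extension on which $c=\delta e$.

On this extension, use Lemma~\ref{lem:select}(b) to change the maps on the $n$-simplices by $-e$. All the boundary maps are now null-homotopic. Lemma~\ref{lem:select}(a) extends them over the $(n+1)$-simplices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
The universal cover of $Y$ is compact. The pairs consisting of an element of $K$ and a lift of it to the cover form a compact group, which maps onto $K$. A field as in the theorem for the cover and this group projects to one for $Y$ and $K$, with arbitrarily small $\varepsilon$ by uniform continuity. So we may assume that $Y$ is simply connected.

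Apply Proposition~\ref{prop:maps} with $n=5^d$, and order $\Z^d$ lexicographically. By (S1) and Kolmogorov's theorem there is a random array $(z_I)$, indexed by the finite subsets $I$ of $\Z^d$, such that $z_I$ has law $\mu_I$ and $z_I|_J=z_J$. The array is $K$-invariant. It is stationary because translations preserve the order. Its restrictions to disjoint subsets of $\Z^d$ are independent.

Let $S$ be a stationary finitely dependent $N$-net, independent of the array. For $x\in\Z^d$ and $s\in S$ put
\[
u_s(x)=\max(0,\,2N-|x-s|),\qquad w_s(x)=\frac{u_s(x)}{\sum_{s'\in S}u_{s'}(x)}.
\]
The denominator is at least $N$. The set $I(x)=\{s\in S:|s-x|\le2N\}$ has at most $5^d$ elements, and $w(x)$ is a point of $\Delta^{I(x)}$. Define
\[
F_x=f_{z_{I(x)}}\big(w(x)\big).
\]
This field is stationary and $K$-invariant. It is finitely dependent because $F_x$ is determined by the net and the array within distance $2N$ of $x$.

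If $|x-y|=1$, then $w(y)$ is also supported in $I(x)$, and $\|w(x)-w(y)\|_1\le2\cdot5^d/N$. Since the maps $f_z$ are compatible with faces, $F_y=f_{z_{I(x)}}(w(y))$. The equicontinuous family $(f_z)$ does not depend on $N$. Hence $F$ is $\varepsilon$-slow when $N$ is large.
\end{proof}

\subsection{From fields to tilings}

\begin{proof}[Proof of (ii)$\Rightarrow$(iii) in Theorem~\ref{thm:boxes}]
Fix $i\ne j$. For a prime $q$, let $\T_q=\{t\in\T:q\nmid t_j\}$ and $B_q=\prod_{t\in\T_q}t_j$. By (ii), the widths $t_i$ with $t\in\T_q$ have greatest common divisor $1$. So every large $n$ is a sum of such widths, and the rectangle $n\times B_q$ can be tiled. There are finitely many distinct sets $\T_q$, so one lower bound on $n$ serves for all $q$. Since $q\nmid B_q$, the numbers $B_q$ also have greatest common divisor $1$, and every large height is a sum of them.
\end{proof}

\begin{proof}[Proof of (iii)$\Rightarrow$(i) in Theorem~\ref{thm:boxes}]
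Let $L\ge2$ be a common multiple of all side lengths in $\T$. Choose $m_0$ so that (iii) holds for all rectangles with sides at least $m_0$. Call a box \emph{good} if all of its sides are at least $m_0$ and at least $d-2$ of them are multiples of $L$.

Every good box can be tiled. To see this, tile its cross-section in the two remaining directions using (iii), and extend each rectangle to a prism in the other $d-2$ directions. Each prism is tiled by a single shape. It therefore suffices to find a stationary finitely dependent partition of $\Z^d$ into good boxes of bounded size. Put $m=m_0+2L$ and $N=8dm\cdot25^d$.

\smallskip
\emph{The field.} Let $\Sigma$ be the simplex with vertex set $\Z/L\Z$, and let
\[
Y=\{y\in\Sigma^d:\ \text{at least $d-2$ of $y_1,\dots,y_d$ are vertices of $\Sigma$}\}.
\]
This is a union of faces of the convex polytope $\Sigma^d$, and it contains all faces of dimension at most two. Hence it is connected and simply connected. The group $K=(\Z/L\Z)^d$ acts on $Y$ by shifting the vertex labels in each factor. Measure distance in $Y$ by the largest difference of barycentric coordinates, and let $F$ be given by Theorem~\ref{thm:slow} with $\varepsilon=1/(13N)$.

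Say that $x$ has \emph{phase $\varphi$ in direction $i$} if the $i$th component of $F_x$ gives weight more than $1/2$ to the vertex $\varphi\in\Z/L\Z$. A site has at most one phase in each direction. By the definition of $Y$ and the choice of $\varepsilon$, every site $x$ has the following property.
\begin{equation}\label{eq:phase}
\begin{gathered}
\text{In each of at least $d-2$ directions, all sites within}\\
\text{distance $6N$ of $x$ have one and the same phase.}
\end{gathered}
\end{equation}

\smallskip
\emph{The cubes.} Take a $12N$-coloring independent of $F$, and let $S$ be the $N$-net obtained from it. We choose radii $r_s\in\{N+1,\dots,2N\}$, for $s\in S$, such that
\[
\big|(s_i\pm r_s)-(s'_i\pm r_{s'})\big|\ge m
\]
for all $i$, all choices of signs, and all distinct $s,s'\in S$ with $|s-s'|\le12N$. Do this in the order of the colors, always taking the least permitted radius. At most $25^d$ points $s'$ are relevant to $s$, and each forbids fewer than $8dm$ values. So a permitted radius exists, and the radii are a block factor of the coloring.

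Start from the cube $\prod_i[s_i-r_s,\,s_i+r_s)$. For each direction $i$ in which $s$ has a phase $\varphi$, move both endpoints of the $i$th interval outward by the least amounts that make them congruent to $\varphi$ modulo $L$. Call the resulting box $Q_s$. These boxes cover $\Z^d$, and $Q_s$ lies within distance $3N$ of $s$.

\smallskip
\emph{The partition.} Fix $s\in S$. Cut $Q_s$ along the hyperplanes that contain faces of the boxes $Q_{s'}$ meeting it. Each piece is a box, and is either contained in or disjoint from every $Q_{s'}$. Keep the pieces that lie in no $Q_{s'}$ with $s'$ lexicographically smaller than $s$. As $s$ varies, the kept pieces partition $\Z^d$.

All the points $s'$ used in cutting $Q_s$, including $s$ itself, are within distance $6N$ of $s$, and so within $12N$ of each other. Every endpoint was moved by less than $L$. Hence all sides of the pieces are at least $m-2L=m_0$. In each direction given by \eqref{eq:phase} for $x=s$, all the cuts have the same coordinate modulo $L$, so the side of each piece is a multiple of $L$. Thus all pieces are good.

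The piece containing $x$ is determined by $x$ and by the coloring and the field within a bounded distance of $x$. So the partition is finitely dependent. Finally, translating the partition by $v$ has the same effect as translating the coloring and the field by $v$, and then applying the element $v\bmod L$ of $K$ to the field. This does not change their joint law, because $F$ is stationary and $K$-invariant. So the partition is stationary.
\end{proof}

\subsection{The planar obstructions are essential}

We use two elementary facts. First, if two independent bounded random variables with the same law almost surely differ by at most $C$, then each is almost surely within $C$ of its mean. As in \cite{HSW}, we apply this to height differences along parallel rows.

Second, a stationary finitely dependent process is mixing under each coordinate shift. Call a measurable function of the process an \emph{eigenfunction} if it has modulus one and such a shift multiplies it by a constant. By mixing, every eigenfunction is almost surely constant, and its eigenvalue is $1$.

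\begin{proof}[Proof of Theorem~\ref{thm:homog}]
Sufficiency is Theorem~\ref{thm:slow}. For necessity, write $Y=K/H$ and suppose that $\pi_1(Y)$ is infinite. The commutator subgroup $K'$ is compact and connected and has finite fundamental group. If it acted transitively, the homotopy sequence would make $\pi_1(Y)$ finite. So $K/K'H$ is a nontrivial torus, and there is a character $\chi$ of $K$ that maps onto the unit circle and is trivial on $H$. It defines a map $\chi:Y\to S^1$.

Suppose that $F$ is a field as in the theorem and is $k$-dependent. Restrict it to a coordinate plane. If $\varepsilon$ is small, then $\chi(F)$ turns by less than $\pi/2$ between neighbors. So $\chi(F)=e^{ih}$ for a real function $h$ on $\Z^2$ whose increments between neighbors are less than $\pi/2$ in absolute value. This function is unique up to adding a multiple of $2\pi$.

The variables $h(n,0)-h(0,0)$ and $h(n,k+1)-h(0,k+1)$ are independent, have the same law, and differ by at most $\pi(k+1)$. Their mean is $\lambda n$ for a constant $\lambda$. Hence $\xi=\sup_{n\in\Z}(h(n,0)-\lambda n)$ is finite. The function $e^{i\xi}$ is an eigenfunction of the horizontal shift, so it is almost surely constant. But applying $g\in K$ to $F$ multiplies it by $\chi(g)$. This contradicts $K$-invariance.
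\end{proof}

\begin{proof}[Proof of (i)$\Rightarrow$(ii) in Theorem~\ref{thm:boxes}]
Suppose that (i) holds and that (ii) fails for $i,j,p,q$. Restrict the tiling to a plane in the directions $i,j$. Every tile meets this plane in a rectangle whose width is a multiple of $p$ or whose height is a multiple of $q$. Subdividing these rectangles gives a stationary $k$-dependent tiling of the plane, for some $k$, by horizontal bars $p\times1$ and vertical bars $1\times q$. Both kinds of bars have positive probability. Otherwise the position of a cell in its bar would give an eigenfunction with eigenvalue different from $1$.

\smallskip
\emph{The height function.} Let $\Gamma=\langle a,b\mid a^p=b^q=1\rangle$. Along the boundaries of tiles, read $a$ for a step to the right and $b$ for a step up. The word around each bar is trivial. So we obtain a function $h$ from the corners of the cells to $\Gamma$, with $h(0,0)=1$. If the cell with lower left corner $(x,y)$ is $r$ rows above the bottom of its bar, then
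\begin{equation}\label{eq:increment}
h(x,y)^{-1}h(x+1,y)=b^{-r}ab^{r}.
\end{equation}
The analogous formula holds for vertical steps.

Consider the tree whose vertices are the cosets $\gamma\langle a\rangle$ and $\gamma\langle b\rangle$, with an edge of length $1/2$ joining these two for each $\gamma\in\Gamma$. Put
\[
f(x)=h(x,0)\langle b\rangle,\qquad D(u,v)=\dist(f(u),f(v)),\qquad \ell_n=\E D(0,n).
\]
The distances $D(u,v)$ are integers. By \eqref{eq:increment}, $D(x,x+1)=1$, and $D(u,v)$ depends only on the cells of row $0$. The corresponding distance for row $k+1$ is an independent copy of $D(u,v)$, and differs from it by a bounded amount. Hence there is $C\ge1$ such that almost surely
\begin{equation}\label{eq:rigid}
\big|D(u,v)-\ell_{|v-u|}\big|\le C\qquad\text{for all }u,v.
\end{equation}

The sequence $\ell_n$ is subadditive. Let $\lambda=\lim\ell_n/n=\inf\ell_n/n$. Along the bottom of a horizontal bar, $f$ returns to its starting point after $p$ steps. So $\ell_p<p$, and $\lambda<1$.

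\smallskip
\emph{The growth is linear up to a bounded error.} We claim that
\begin{equation}\label{eq:linear}
\lambda n\le\ell_n\le\lambda n+18C.
\end{equation}
Only the upper bound needs proof, and we may assume that $\ell_n>18C$. Take a sample satisfying \eqref{eq:rigid}. The path $f(0),\dots,f(n)$ visits every $\langle b\rangle$-vertex on the geodesic between its ends. Let $t$ be a time at which it visits such a vertex closest to the midpoint, and let $t'=n-t$. By \eqref{eq:rigid},
\[
\ell_t+\ell_{t'}\le\ell_n+3C,\qquad \min(\ell_t,\ell_{t'})>7C.
\]
Now join the values of $f$ at the times $0,\,t,\,n,\,n+t,\,2n,\dots$ by geodesics. By \eqref{eq:rigid}, each geodesic is longer than $6C$, and consecutive ones overlap in length at most $(\ell_t+\ell_{t'}-\ell_n+3C)/2\le3C$. So the overlaps at the two ends of a geodesic are disjoint. In a tree, the distance between the ends of such a chain is its total length minus twice the sum of the overlaps. Therefore, for every $M\ge1$,
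\[
D(0,Mn)\ge M(\ell_t+\ell_{t'}-2C)-12CM\ge M(\ell_n-14C).
\]
Letting $M\to\infty$ proves \eqref{eq:linear}.

\smallskip
\emph{The slope is zero.} Suppose that $\lambda>0$. Then $f(-M)$ leaves every bounded set as $M\to\infty$, so its projection to the geodesic from $f(0)$ to $f(v)$ is eventually constant. Thus
\[
\beta(v)=\lim_{M\to\infty}\big(D(-M,v)-D(-M,0)\big)
\]
exists and is an integer. By \eqref{eq:rigid} and \eqref{eq:linear}, $\xi=\sup_{v\in\Z}(\beta(v)-\lambda v)$ is finite. The horizontal shift replaces $\beta(v)$ by $\beta(v+1)-\beta(1)$, and so replaces $\xi$ by $\xi+\lambda-\beta(1)$. Hence $e^{2\pi i\xi}$ is an eigenfunction with eigenvalue $e^{2\pi i\lambda}$. This is impossible, since $0<\lambda<1$. So $\lambda=0$, and the distances along rows are uniformly bounded. By symmetry, so are the distances along columns.

\smallskip
\emph{The center.} It follows that the union of the edges $h(x,y)$ is a bounded subset of the tree. Let $o$ be the center of the smallest ball containing it. The horizontal shift replaces $o$ by $h(1,0)^{-1}o$, and the vertical shift replaces it by $h(0,1)^{-1}o$. In particular, the event that $o$ is an $\langle a\rangle$-vertex is invariant, so it has probability $0$ or $1$.

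Suppose that it has probability $0$. The homomorphism $\alpha:\Gamma\to\Z/p\Z$ with $\alpha(a)=1$ and $\alpha(b)=0$ is well defined on edges and on $\langle b\rangle$-vertices, so $\alpha(o)$ is defined. By \eqref{eq:increment}, the horizontal shift decreases $\alpha(o)$ by $1$. Then $e^{2\pi i\alpha(o)/p}$ is an eigenfunction with eigenvalue different from $1$, a contradiction. If the event has probability $1$, the same argument applies to the exponent sum of $b$ modulo $q$ and the vertical shift.
\end{proof}

\end{document}
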